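\documentclass{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{proposition*}{Proposition}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TM}{\mathsf{M}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\src}[1]{\underline{#1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Zero-error list-decoding capacity is uncomputable}
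\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For each list size $L$, a finite classical memoryless channel has a zero-error capacity $C_L$, the best rate at which the receiver can always narrow the message down to $L$ candidates. For $L=1$ this is given by the Shannon capacity of a graph. For $L\geq 2$ it includes the K\"orner--Marton capacity of $(L+1)$-uniform hypergraphs. We prove that $C_L$ is uncomputable for every fixed $L\geq 2$. In more detail: 1) No algorithm approximates $C_L$ to within any fixed number of bits. In particular, the Shannon capacity of $3$-uniform hypergraphs is uncomputable. 2) No computable hierarchy of upper bounds comes within a constant of $C_L$. 3) The growth rate of anticodes for a signed additive cost is uncomputable. We obtain the third statement from the undecidability of subgroup tests, and the first from the third by a random coding construction. The case $L=1$ is not settled here.
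\end{abstract}

\section{Introduction}

\paragraph{Zero-error communication.}
When no decoding error is tolerated, the transition probabilities of a channel become irrelevant. What remains is the relation recording which inputs can produce which outputs. Shannon showed that the capacity for unique decoding depends only on a graph derived from this relation, the \emph{confusability graph}~\cite{Shannon}. The same passage from channels to relations and graphs is available for quantum channels~\cite{DSW}, and for channels subject to a symmetry constraint~\cite{Verdon}.

This reduction has not made zero-error capacities easy to determine. They are limits over all block lengths, and the general upper bounds that we have, such as those of Lov\'asz~\cite{Lovasz} and Haemers~\cite{Haemers}, are not always tight. It is a long-standing question whether these limits can be computed at all~\cite{AL,BD}. In this work we give a negative answer for classical channels, as soon as the receiver is allowed two guesses.

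\paragraph{List decoding and hypergraphs.}
Let $N:X\to Y$ be a channel between finite alphabets. Following Elias~\cite{Elias}, we fix an integer $L$ and ask the receiver to produce at most $L$ messages, one of which is certain to be correct. The optimal rate is the \emph{zero-error list-decoding capacity} $C_L(N)$. It depends only on which sets of at most $L+1$ inputs share a possible output.

If all sets of $L$ inputs share an output, the remaining information is an $(L+1)$-uniform hypergraph on $X$. The quantity $C_L$ is then the hypergraph version of the Shannon capacity, introduced by K\"orner and Marton~\cite{KM}. Perfect hashing~\cite{FK}, including the trifference problem, is a special case; see the survey~\cite{KO}. As $L\to\infty$ the capacities $C_L(N)$ increase to a limit given by a linear programme~\cite{Elias}. One might therefore hope that they become tractable once $L$ is large enough. We will see that this does not happen for any finite $L$.

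\subsection{Our results}

Throughout, $L\geq 2$ is a fixed integer and logarithms are to base $2$. Channels have rational transition probabilities, and their alphabets are part of the input.

\paragraph{Uncomputability.} Our main result is a reduction from the halting problem with an arbitrarily large gap.

\begin{theorem*}[Thm.~\ref{thm:main}]
There is an algorithm which, given a Turing machine $\TM$ and a positive integer $g$, outputs an $(L+1)$-uniform hypergraph, with associated channel $N$, and an integer $t$, such that
\[
\TM\text{ halts}~\Rightarrow~C_L(N)\geq t+g,
\qquad\qquad
\TM\text{ does not halt}~\Rightarrow~C_L(N)\leq t.
\]
\end{theorem*}
\noindent
There is a single sender and a single receiver. The channel has no memory and no state, and each of its outputs is compatible with at most $L+1$ inputs.

\begin{corollary*}[Cor.~\ref{cor:consequences}]
No algorithm approximates $C_L$ to within a fixed additive constant, and no computable hierarchy of upper bounds comes within a constant of $C_L$.
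\end{corollary*}
\noindent
Thus no effective formula for $C_L$ exists, and no hierarchy of semidefinite programmes or rank bounds can determine it in general.

\paragraph{Anticodes.} The proof passes through an extremal problem of independent interest. Let $w:\Sigma\times\Sigma\to\Z$ be a cost on a finite alphabet, which may be asymmetric and may take both signs. A set $Z\subseteq\Sigma^n$ is a \emph{$t$-anticode} if $\sum_k w(z_k,z'_k)\leq t$ for all $z,z'\in Z$. For the Hamming cost, the largest anticodes are known exactly~\cite{AK}.

\begin{theorem*}[Thm.~\ref{thm:anticode}, abridged]
From $\TM$ and $g$ one can compute $\Sigma$, $w$ and an integer $q$ with the following property. If $\TM$ halts, there is a $0$-anticode of size $q^n$ in $\Sigma^n$ for some $n$. Otherwise, for every $n$, each $2n$-anticode in $\Sigma^n$ has size at most $(q/2^g)^n$.
\end{theorem*}
\noindent
The cost is chosen so that in any large anticode some entries of each letter must be copies of entries in other positions. The pattern of copying is an action of a free group on the set of positions, and it is undecidable whether a finite action can have prescribed stabilisers~\cite{BCLV,BCV}.

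\paragraph{From anticodes to channels.} Confusability is a conjunction over positions, whereas the anticode condition is a threshold on a sum. We convert one into the other using the spare codewords in a list. Two codewords determine, position by position, how closely the remaining ones must agree with the first. If the total cost of the two is large, the pigeonhole principle supplies the remaining ones (Proposition~\ref{prop:converse}). In the halting case the costs cancel exactly, whichever codewords play these roles in each position, and a random code succeeds (Proposition~\ref{prop:achieve}).

This step needs a third codeword. It therefore does not decide whether the Shannon capacity of a graph is computable.

\subsection{Related work}

\paragraph{Uncomputable capacities.}
Boche and Deppe~\cite{BD} showed that the zero-error capacity is not computable from \emph{real} transition probabilities. That result exploits the discontinuity of the capacity where a probability vanishes, and it does not apply when the underlying relation is given exactly. Uncomputability is also known for channels with memory~\cite{EPG} and for various multi-user networks; see~\cite{Gauss} and its references. Bhattacharyya, Mehta and Zhao~\cite{BMZ} proved undecidability for a restricted entanglement-assisted one-shot zero-error capacity. We are not aware of an earlier undecidability result for $C_L$ or for hypergraph capacity.

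\paragraph{Subgroup tests.}
Our source of hardness is the theorem of Bowen, Chapman, Lubotzky and Vidick~\cite{BCLV} and Bowen, Chapman and Vidick~\cite{BCV} behind the refutation of the Aldous--Lyons conjecture. The closest earlier work is that of Xiao~\cite{Xiao}, who used it to show that the quantum capacity is uncomputable. There too the block supplies the points of a finite action, and each letter proposes colours for the neighbours of a point. Xiao recovers the action from a difference of entropies, and observes that this difference is additive when the outputs are classical. Our channels are classical, and we recover the action from worst-case constraints on pairs of codewords.

\paragraph{Dictatorship tests.}
Forcing a function to copy one coordinate by correlating its values at noisy inputs is a standard technique in hardness of approximation; see~\cite{KKMO,ODonnell}. We use the stability theorem of Friedgut, Kalai and Naor~\cite{FKN}. It matters here that the error in that theorem is linear.

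\section{Background}

\subsection{Channels and list codes}

Let $N:X\to Y$ be a channel. A set of inputs is \emph{confusable} if there is an output which each of them produces with positive probability. Words $x^0,\dots,x^L\in X^n$ are \emph{confusable} if $\{x^0_k,\dots,x^L_k\}$ is confusable for every position $k\in[n]:=\{1,\dots,n\}$.

\begin{definition}
An \emph{$L$-code} is a subset of $X^n$ containing no $L+1$ distinct confusable words. We write $M_L(N,n)$ for the largest size of an $L$-code, and
\[
C_L(N):=\limsup_{n\to\infty}\frac1n\log M_L(N,n).
\]
\end{definition}
\noindent
Equivalently, an $L$-code is one for which every output word is compatible with at most $L$ codewords. All our bounds hold for the lower limit as well.

\begin{definition}\label{def:hyperchannel}
Let an $(L+1)$-uniform hypergraph on $X$ be given. The outputs of its \emph{associated channel} are the edges, together with the nonempty subsets of $X$ of size at most $L$. On input $x$ the channel returns a uniformly random output containing $x$.
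\end{definition}
\noindent
For this channel, $L+1$ letters are confusable precisely when two of them coincide or they form an edge. Its capacity $C_L$ is the capacity, in the convention of~\cite{KM}, of the complementary hypergraph.

\subsection{Subgroup tests}

Let $S$ be a nonempty finite set, and let $\mathbb{F}$ be the free group on $S$, with identity $e$. By an \emph{action} we mean a left action of $\mathbb{F}$ on a nonempty finite set.

\begin{definition}
A \emph{test} consists of $S$, the ball $B\subset\mathbb{F}$ of reduced words of length at most $R$ for some $R\geq1$, and a family $\mathcal{A}$ of subsets of $B$. A point $k$ of an action \emph{passes} if $\{v\in B \mid vk=k\}\in\mathcal{A}$, and otherwise \emph{fails}.
\end{definition}

\begin{theorem}[{\cite[Thms. 7.3, 7.4]{BCLV} with \cite[Thm. 2.31]{BCV}; see also \cite[Prop. 2]{Xiao}}]\label{thm:tests}
There is an algorithm which, given a Turing machine $\TM$, outputs a test and a rational $\lambda>0$ such that:
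\begin{enumerate}
\item If $\TM$ halts, there is an action in which every point passes.
\item If $\TM$ does not halt, then in every action at least a fraction $\lambda$ of the points fail.
\end{enumerate}
\end{theorem}
\noindent
In the references a test is a probability distribution on finitely many conditions of this kind. The second conclusion there is that a random condition fails at a random point with probability at least $\lambda$. To obtain the form above, choose $R$ so that $B$ contains all the words involved, and let $\mathcal{A}$ be the conjunction of the conditions of positive probability.

\subsection{Two facts about product spaces}

All product spaces carry the uniform measure. The theorem of Friedgut, Kalai and Naor~\cite{FKN}, \cite[\S2.5]{ODonnell} reads as follows. If $g:\{\pm1\}^r\to\{\pm1\}$ is within squared $L^2$ distance $\eta$ of a homogeneous linear function, then $g$ agrees with a coordinate, or with its negative, with probability $1-O(\eta)$. The implied constant is absolute.

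We need a version for the group $Q:=\{1,i,-1,-i\}$. For $f:Q^r\to Q$ put
\[
\eta(f):=1-\sum_{t=1}^r\big|\E\,f(p)\overline{p_t}\big|^2 .
\]

\begin{lemma}\label{lem:fkn}
For every $f:Q^r\to Q$ there are $t\in[r]$ and $\zeta\in Q$ such that $\Pr[f(p)\neq\zeta p_t]=O(\eta(f))$, with an absolute implied constant.
\end{lemma}
\begin{proof}
Write $\eta=\eta(f)$, and let $f_1$ be the orthogonal projection of $f$ onto the span of the $p_t$. Then $\E|f-f_1|^2=\eta$. Writing $(1+i)p_t=\xi_t+i\xi'_t$ identifies $Q^r$ with $\{\pm1\}^{2r}$. For a complex linear form $\phi=\sum_t\mu_tp_t$ we have
\[
\Re((1+i)\phi)=\sum_t\big(\xi_t\Re\mu_t-\xi'_t\Im\mu_t\big),
\qquad
\E\big(\Re((1+i)\phi)\big)^2=\E|\phi|^2.
\]
The function $g=\Re((1+i)f)$ takes values in $\{\pm1\}$, and is within squared distance $2\eta$ of the linear function $\Re((1+i)f_1)$. It is therefore within squared distance $O(\eta)$ of a signed coordinate, and every signed coordinate has the form $\Re((1+i)\zeta p_t)$. Taking $\phi=f_1-\zeta p_t$ gives $\E|f_1-\zeta p_t|^2=O(\eta)$, and so $\E|f-\zeta p_t|^2=O(\eta)$. Distinct elements of $Q$ are at squared distance at least $2$.
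\end{proof}

\begin{lemma}\label{lem:conc}
Let $\Omega$ be finite and let $A\subseteq\Omega^n$ have measure at least $2^{-\delta n}$. Then the expected Hamming distance from a random point to $A$ is at most $n\sqrt\delta$.
\end{lemma}
\begin{proof}
Let $\mu$ be the expected distance. The distance changes by at most $1$ when one coordinate changes. By McDiarmid's inequality~\cite{McDiarmid}, it is zero with probability at most $e^{-2\mu^2/n}$. Hence $2^{-\delta n}\leq e^{-2\mu^2/n}$.
\end{proof}

\section{Anticodes and subgroup tests}

In the halting case we will need a cancellation property of $(L+1)$-tuples of words, which is stronger than the anticode condition on pairs. We build it into the definition.

\begin{definition}
A \emph{cost system} consists of a nonempty finite set $\Sigma$, a map $P$ from $\Sigma$ to a set $\Omega$ of size $q$, and a symmetric function $\theta:\Sigma^{L+1}\to\Z$ vanishing on constant tuples. Its \emph{cost} is
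\[
w(x,x'):=\theta(x,\dots,x,x').
\]
A set $Z\subseteq\Sigma^n$ is a \emph{$t$-anticode} if $\sum_kw(z_k,z'_k)\leq t$ for all $z,z'\in Z$. It is \emph{perfect} if applying $P$ in every position gives a bijection $Z\to\Omega^n$, and
\begin{equation}\label{eq:perfect}
\sum_{k=1}^n\theta(z^0_k,\dots,z^L_k)=0\qquad\text{for all }z^0,\dots,z^L\in Z.
\end{equation}
\end{definition}
\noindent
A perfect set is in particular a $0$-anticode of size $q^n$. If $Z\subseteq\Sigma^n$ is perfect then so is $Z^r\subseteq\Sigma^{rn}$. The aim of this section is the following theorem.

\begin{theorem}\label{thm:anticode}
There is an algorithm which, given a Turing machine $\TM$ and a positive integer $g$, outputs a cost system with $q$ a power of two, such that:
\begin{enumerate}
\item If $\TM$ halts, there is a perfect subset of $\Sigma^n$ for some $n$.
\item If $\TM$ does not halt, then for every $n$, each $2n$-anticode in $\Sigma^n$ has size at most $(q/2^g)^n$.
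\end{enumerate}
\end{theorem}

\subsection{The cost system of a test}

Fix a test $(S,B,\mathcal{A})$ and a rational $\lambda>0$, and put $h:=|B|$.

\paragraph{The alphabet.} Let $\widetilde\Sigma$ be the set of tuples $x$ with entries
\[
a_v\in Q\quad(v\in\{e\}\cup S),\qquad\qquad b_v\in Q,\quad c_v\in[h]\quad(v\in B).
\]
We call $a_e$ and $b_e$ the \emph{sources}, and set $P(x):=(a_e,b_e)\in Q^2$. The other entries $a_s$ and $b_v$ are the \emph{wires}. The source $\src o$ of a wire $o$ is $a_e$ if $o=a_s$, and $b_e$ if $o=b_v$. The entries $c_v$ are the \emph{colours}. Informally, the entries with subscript $v$ in position $k$ claim to be copies of the entries with subscript $e$ in position $vk$.

Let $A(x):=\{v\in B\mid c_v=c_e\}$. The alphabet $\Sigma\subseteq\widetilde\Sigma$ consists of the tuples satisfying
\begin{equation}\label{eq:valid}
A(x)\in\mathcal{A},\qquad\qquad b_v=b_e\quad\text{for all }v\in A(x).
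\end{equation}
We encode each pair $(b_v,c_v)$ by the integer
\[
y_v:=c_v\big(\Re b_v+(h+1)\Im b_v\big).
\]
This encoding is injective and satisfies $|y_v|\leq h(h+1)$. For fixed $c_v$ and uniform $b_v$, the mean of $y_v$ is zero.

\paragraph{The weights.} Number the wires $o_1,\dots,o_r$, and give $o_j$ the weight $\gamma_{o_j}:=(r+1)^{r+1}+(r+1)^j$.

\begin{lemma}\label{lem:weights}
Let $I$ be a set of wires, and let $n_o$ be nonnegative integers with $\sum_on_o\gamma_o=\sum_{o\in I}\gamma_o$. Then $n_o=1$ for $o\in I$, and $n_o=0$ otherwise.
\end{lemma}
\begin{proof}
The right hand side is less than $(|I|+1)(r+1)^{r+1}$, so $\sum_on_o\leq|I|\leq r$. Now compare the digits of both sides in base $r+1$.
\end{proof}
\noindent
Let $\mathcal{E}:=\{(v,s)\in B\times S\mid vs\in B\}$. Give its elements weights $\kappa_{v,s}$ which are distinct powers of $2h(h+1)+1$. If integers $d_{v,s}$ with $|d_{v,s}|\leq2h(h+1)$ satisfy $\sum\kappa_{v,s}d_{v,s}=0$, then all of them are zero.

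\paragraph{The cost.} For $\alpha,\alpha'\in Q$ put $\langle\alpha,\alpha'\rangle:=\Im(\overline\alpha\alpha')$. This is antisymmetric, and is unchanged when both arguments are multiplied by the same element of $Q$. Let $x,x'\in\widetilde\Sigma$, and mark the entries of $x'$ by primes. We define
\begin{align*}
H(x,x')&:=\sum_{o}\gamma_o\big(\langle\src o,\src o'\rangle-\langle o,o'\rangle\big),\\
C(x,x')&:=\ind\big[(c_v)_{v\in B}\neq(c'_v)_{v\in B}\big],\\
D(x,x')&:=\sum_{o}\big(\ind[o\neq o']-\ind[\src o\neq\src o']\big),\\
T(x,x')&:=\sum_{(v,s)\in\mathcal{E}}\kappa_{v,s}\Big(\langle a_e,a'_e\rangle(y_v+y'_v)-\langle a_s,a'_s\rangle(y_{vs}+y'_{vs})\Big),
\end{align*}
and
\begin{equation}\label{eq:cost}
w:=\Lambda(H+C)+D+T.
\end{equation}
Here $\Lambda$ is a positive integer, to be chosen in Proposition~\ref{prop:sound}. The term $H$ will force each wire to be a permuted copy of its source, and $C$ will force the colours to be constant. The term $D$ will force the sources to determine everything else, and $T$ will force the permutations to compose correctly.

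The function $w$ is written above as an integer combination of terms $\psi(\alpha(x),\alpha(x'))$. In each term $\alpha$ selects some entries of a tuple, and $\psi$ vanishes when its arguments are equal. Extend each $\psi$ to a symmetric function $\psi^\sharp$ of $L+1$ arguments, as follows. If $L$ of the arguments equal $u$ and the other is $u'\neq u$, the value is $\psi(u,u')$. In all other cases the value is $0$. This is unambiguous because $L\geq2$. Let $\theta(x^0,\dots,x^L)$ be the same integer combination of the terms $\psi^\sharp(\alpha(x^0),\dots,\alpha(x^L))$. Then $\theta$ is symmetric, vanishes on constant tuples, and satisfies $\theta(x,\dots,x,x')=w(x,x')$.

\begin{notation}
We write an element of $(Q^2)^n$ as $p=(p_k)_{k\in[n]}$, with $p_k=(p^a_k,p^b_k)$. We also write $p_t$ for its $2n$ individual coordinates, where $t\in\{a,b\}\times[n]$.
\end{notation}

\begin{proposition}\label{prop:complete}
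If there is an action on $[n]$ in which every point passes, then $\Sigma^n$ has a perfect subset.
\end{proposition}
\begin{proof}
Join $k$ to $vk$ whenever $v\in B$ and $vk\neq k$. Since $B$ is closed under inverses, this graph has maximum degree less than $h$. It therefore has a proper colouring $c:[n]\to[h]$. For $p\in(Q^2)^n$ define a word $z(p)$ whose $k$-th letter has entries
\[
a_v=p^a_{vk},\qquad b_v=p^b_{vk},\qquad c_v=c(vk).
\]
Then $A(z(p)_k)=\{v\in B\mid vk=k\}$, so~\eqref{eq:valid} holds. Moreover $P(z(p)_k)=p_k$. Let $Z$ be the set of all these words.

The colours do not depend on $p$, so the term of $\theta$ coming from $C$ vanishes on $Z$. The other terms come in pairs, with opposite coefficients and the same $\psi$. In each pair the two selections $\alpha,\beta$ satisfy $\beta(z_k)=\alpha(z_{uk})$ for all $z\in Z$ and $k\in[n]$, for a fixed $u\in B$. For instance, in $T$ we have $\alpha=(a_e,y_v)$, $\beta=(a_s,y_{vs})$ and $u=s$. As $k\mapsto uk$ is a permutation, each pair cancels on summing over $k$. This proves~\eqref{eq:perfect}.
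\end{proof}

\subsection{Rigidity}

We now work towards a converse. In this subsection the constants implied by $O(\cdot)$ are computable from the test. They never depend on $n$ or on the maps considered, and they do not depend on $\Lambda$ until its value has been fixed.

For maps $\Phi,\Psi:(Q^2)^n\to\widetilde\Sigma^n$, put
\[
d(\Phi,\Psi):=\Pr_{p,k}[\Phi(p)_k\neq\Psi(p)_k],
\]
where $p$ and $k$ are uniform. A \emph{coupling} is a random pair $(p,p')$ in which both $p$ and $p'$ are uniform. It is a \emph{product coupling} if the $2n$ pairs $(p_t,p'_t)$ are independent. Given a coupling and a function $\varphi$ on $\widetilde\Sigma\times\widetilde\Sigma$, we write
\[
\E_\Phi(\varphi):=\E_{p,p',k}\,\varphi(\Phi(p)_k,\Phi(p')_k).
\]
Since both marginals are uniform,
\begin{equation}\label{eq:lip}
|\E_\Phi(\varphi)-\E_\Psi(\varphi)|\leq4\max|\varphi|\cdot d(\Phi,\Psi).
\end{equation}

\begin{definition}
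A map $\Psi:(Q^2)^n\to\widetilde\Sigma^n$ is \emph{systematic} if $P(\Psi(p)_k)=p_k$ for all $p,k$. It is \emph{rigid} if, in addition:
\begin{itemize}
\item The colours of $\Psi(p)_k$ do not depend on $p$.
\item For each wire $o$ there are a permutation $\pi_o$ of $[n]$ and constants $\zeta_{o,k}\in Q$ such that, for all $p$, the entry $o$ in position $k$ equals $\zeta_{o,k}$ times the entry $\src o$ in position $\pi_o(k)$.
\end{itemize}
\end{definition}
\noindent
For a rigid map $\Psi$ we have
\begin{align}
\E_\Psi(H)=\E_\Psi(C)=\E_\Psi(D)&=0&&\text{for every coupling,}\label{eq:rigid1}\\
\E_\Psi(T)&=0&&\text{for every product coupling.}\label{eq:rigid2}
\end{align}
Indeed, $C$ vanishes identically, and the terms of $H$ and $D$ cancel on summing over $k$. Each term of $T$ is a function of the $a$-coordinates of $p,p'$, multiplied by a function of the $b$-coordinates with mean zero. In a product coupling these two factors are independent.

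\begin{lemma}\label{lem:rigid}
Let $\Phi$ be systematic, and suppose that $\E_\Phi(H+C)\leq\Delta$ for every product coupling. Then $d(\Phi,\Psi)=O(\Delta)$ for some rigid $\Psi$.
\end{lemma}
\begin{proof}
Since $C\geq0$, we have $\E_\Phi(H)\leq\Delta$ for every product coupling. We modify $\Phi$ in three steps.

\emph{Each wire copies one coordinate.} Independently for each $t$, let $p'_t=ip_t$ with probability $1/2$, and otherwise let $p'_t$ be uniform and independent of $p_t$. Expand a function $f:(Q^2)^n\to Q$ in the characters $\prod_tp_t^{\nu_t}$, where $\nu\in(\Z/4)^{2n}$. Then
\[
\E\,\overline{f(p)}f(p')=\sum_\nu|\widehat f(\nu)|^2\,2^{-|\nu|}\,i^{\sum_t\nu_t},
\]
where $|\nu|$ is the number of nonzero entries of $\nu$. The imaginary part of $2^{-|\nu|}i^{\sum_t\nu_t}$ is $1/2$ for the characters $p_t$, and at most $1/4$ for all other characters. Therefore
\[
\E\langle f(p),f(p')\rangle\leq\tfrac12-\tfrac14\eta(f).
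\]
For a source the expectation is exactly $1/2$. Let $f_{o,k}(p)$ be the entry $o$ of $\Phi(p)_k$. We obtain
\[
\frac1{4n}\sum_{o,k}\gamma_o\,\eta(f_{o,k})\leq\E_\Phi(H)\leq\Delta .
\]
Using Lemma~\ref{lem:fkn}, replace each $f_{o,k}$ by a function $\zeta_{o,k}\,p_{t(o,k)}$. The resulting map $\Phi'$ satisfies $d(\Phi,\Phi')=O(\Delta)$.

\emph{Each wire is a permutation of its source.} For a coordinate $t$, let $I_t$ be the set of wires with source $a_e$ if $t$ is an $a$-coordinate, and with source $b_e$ if $t$ is a $b$-coordinate. Define the integer
\[
e_t:=\sum_{o\in I_t}\gamma_o-\sum_{(o,k)\,:\,t(o,k)=t}\gamma_o .
\]
Consider the product coupling $p'_t=i^{\operatorname{sgn}(e_t)}p_t$. Since $\langle p_t,p'_t\rangle=\operatorname{sgn}(e_t)$, we have $\E_{\Phi'}(H)=\frac1n\sum_t|e_t|$. By~\eqref{eq:lip} this is $O(\Delta)$. Hence $e_t=0$ for all but $O(\Delta)n$ coordinates.

By Lemma~\ref{lem:weights}, a coordinate with $e_t=0$ is copied exactly once by each wire in $I_t$, and never by any other wire. Fix a wire $o$. It follows that $k\mapsto t(o,k)$ restricts to a bijection between $n-O(\Delta)n$ positions and as many coordinates of the source $\src o$. Extend this bijection to a permutation $\pi_o$, and change the wire in the remaining positions accordingly.

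\emph{The colours are constant.} Let $p$ and $p'$ be independent. Since $H$ is antisymmetric, $\E_\Phi(H)=0$, so $\E_\Phi(C)\leq\Delta$. The probability that a random variable differs from its most likely value is at most the probability that it differs from an independent copy. We may therefore replace the colours in each position by their most likely joint value, moving the map by a distance of at most $\Delta$.

After these three changes the map is rigid.
\end{proof}

\begin{proposition}\label{prop:sound}
From the test and $\lambda$ one can compute a positive integer $\Lambda$ and a rational $\varepsilon>0$ with the following property. Suppose that $\Phi:(Q^2)^n\to\Sigma^n$ satisfies
\[
\Pr_{p,k}[P(\Phi(p)_k)\neq p_k]\leq\varepsilon,
\qquad\qquad
\sum_kw(\Phi(p)_k,\Phi(p')_k)\leq\varepsilon n\quad\text{for all }p,p'.
\]
Then there is an action on $[n]$ in which fewer than $\lambda n$ points fail.
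\end{proposition}
\begin{proof}
The second hypothesis gives $\E_\Phi(w)\leq\varepsilon$ for every coupling.

\emph{The map is nearly rigid.} Let $\Psi$ be a rigid map minimising $\eta:=d(\Phi,\Psi)$. For any product coupling, \eqref{eq:lip}, \eqref{eq:rigid1} and~\eqref{eq:rigid2} give $|\E_\Phi(D+T)|=O(\eta)$. By~\eqref{eq:cost},
\[
\E_\Phi(H+C)\leq\frac{\varepsilon+O(\eta)}{\Lambda}.
\]
Overwriting the sources of $\Phi(p)_k$ by $p_k$ gives a systematic map within distance $\varepsilon$ of $\Phi$. By~\eqref{eq:lip}, it satisfies the hypothesis of Lemma~\ref{lem:rigid} with $\Delta=O(\varepsilon+\eta/\Lambda)$. The minimality of $\eta$ then gives
\[
\eta\leq C_1(\varepsilon+\eta/\Lambda)
\]
for a computable positive integer $C_1$ independent of $\Lambda$. We fix $\Lambda:=2C_1$, so that $\eta\leq2C_1\varepsilon$. From~\eqref{eq:lip} and~\eqref{eq:rigid1} we conclude that, for every coupling,
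\begin{equation}\label{eq:Tsmall}
\E_\Psi(T)=\E_\Psi(w)\leq O(\varepsilon).
\end{equation}

\emph{The permutations compose.} Let $\mathbb{F}$ act on $[n]$ by $sk:=\pi_{a_s}(k)$ for $s\in S$, using the permutations of $\Psi$. Write $y_v(k)$ for the value of $y_v$ in $\Psi(p)_k$. It depends only on the $b$-coordinates of $p$, and so does the integer
\[
d_k:=\sum_{(v,s)\in\mathcal{E}}\kappa_{v,s}\big(y_v(k)-y_{vs}(s^{-1}k)\big).
\]
Define $p'$ by keeping the $b$-coordinates of $p$ and multiplying each $p^a_k$ by $i^{\operatorname{sgn}(d_k)}$. Then $p'$ is uniform, so this is a coupling. In position $k$ we have $y'_v=y_v$, and
\[
\langle a_e,a'_e\rangle=\operatorname{sgn}(d_k),\qquad\langle a_s,a'_s\rangle=\operatorname{sgn}(d_{sk}).
\]
Reindexing the terms involving $a_s$ gives $\sum_kT(\Psi(p)_k,\Psi(p')_k)=2\sum_k|d_k|$. By~\eqref{eq:Tsmall}, $\Pr_{p,k}[d_k\neq0]=O(\varepsilon)$. By the choice of the weights $\kappa_{v,s}$, it follows that
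\begin{equation}\label{eq:step}
\Pr_{p,k}[y_{vs}(k)\neq y_v(sk)]=O(\varepsilon)\qquad\text{for all }(v,s)\in\mathcal{E}.
\end{equation}
We claim that
\begin{equation}\label{eq:words}
\Pr_{p,k}[y_v(k)\neq y_e(vk)]=O(\varepsilon)\qquad\text{for all }v\in B.
\end{equation}
We use induction on the length of the reduced word $v$. If $v=us$ with $s\in S$, apply~\eqref{eq:step} to $(u,s)$ and then the claim for $u$. If $v=us^{-1}$, apply~\eqref{eq:step} to $(v,s)$ at the point $s^{-1}k$. This compares $y_v(k)$ with $y_u(s^{-1}k)$, and again the claim for $u$ applies. In both cases we use that translates of a uniform point are uniform.

\emph{Most points pass.} Call $k$ \emph{good} if, with probability greater than $1/2$ over $p$, we have both $\Psi(p)_k=\Phi(p)_k$ and $y_v(k)=y_e(vk)$ for all $v\in B$. By~\eqref{eq:words} and Markov's inequality, all but $O(\varepsilon)n$ points are good.

Let $c(k)$ be the constant colour $c_e$ of $\Psi(p)_k$. For good $k$, with probability greater than $1/2$ the letter $\Psi(p)_k$ lies in $\Sigma$ and has entries $c_v=c(vk)$ and $b_v=p^b_{vk}$ for all $v\in B$. By~\eqref{eq:valid}, the set $A:=\{v\in B\mid c(vk)=c(k)\}$ belongs to $\mathcal{A}$. Moreover, for each $v\in A$ we have $p^b_{vk}=p^b_k$ with probability greater than $1/2$. Distinct coordinates agree with probability $1/4$, so $vk=k$. Conversely, $vk=k$ implies $v\in A$. Thus every good point passes, and it suffices to choose $\varepsilon$ so that the bound $O(\varepsilon)$ on the fraction of other points is less than $\lambda$.
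\end{proof}

\subsection{The gap for anticodes}

\begin{proof}[Proof of Theorem~\ref{thm:anticode}]
Apply Theorem~\ref{thm:tests} to $\TM$. Form the cost system above, with $q=16$ and with $\Lambda,\varepsilon$ from Proposition~\ref{prop:sound}. If $\Sigma$ is empty then $\TM$ does not halt, by Proposition~\ref{prop:complete}, and we output a one-letter system with $q=2^g$. We assume from now on that $\Sigma$ is nonempty.

Let $h_2$ be the binary entropy. Compute a rational $0<\delta\leq\min(\varepsilon,1/2)$ such that
\[
\delta':=\delta+h_2(\delta)+\delta\log|\Sigma|\leq\varepsilon^2 .
\]
We claim that if $\TM$ does not halt, then every $\delta n$-anticode $Z\subseteq\Sigma^n$ satisfies
\begin{equation}\label{eq:smallgap}
|Z|\leq(16\cdot2^{-\delta})^n.
\end{equation}

Suppose that $Z$ is larger. The functions $H$ and $T$ are antisymmetric. Hence if $P(x)=P(x')$ then
\[
w(x,x')+w(x',x)=2\Lambda C(x,x')+2\sum_o\ind[o\neq o']\geq2\cdot\ind[x\neq x'].
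\]
Two words of $Z$ with the same image under $P$ therefore differ in at most $\delta n$ positions. It follows that the fibres of $P$ on $Z$ have size at most $2^{h_2(\delta)n}|\Sigma|^{\delta n}$, and that $P(Z)\subseteq(Q^2)^n$ has measure at least $2^{-\delta'n}$.

For each $p$, let $\Phi(p)$ be a word of $Z$ whose image under $P$ is closest to $p$ in Hamming distance. By Lemma~\ref{lem:conc}, $\Phi$ satisfies the first hypothesis of Proposition~\ref{prop:sound}. It satisfies the second because $Z$ is a $\delta n$-anticode. We obtain an action in which less than a fraction $\lambda$ of the points fail, contradicting Theorem~\ref{thm:tests}. This proves~\eqref{eq:smallgap}.

Finally, choose an integer $r\geq\max(2,g)/\delta$. We output the cost system with alphabet $\Sigma^r$, with $P$ applied entrywise, and with $\theta$ summed over the $r$ entries. It has $q=16^r$. If $\TM$ halts, Proposition~\ref{prop:complete} gives a perfect set $Z$ for the original system, and $Z^r$ is a perfect set for the new one. If $\TM$ does not halt, a $2n$-anticode in $(\Sigma^r)^n$ is a $\delta rn$-anticode in $\Sigma^{rn}$. By~\eqref{eq:smallgap} its size is at most $(16^r2^{-\delta r})^n\leq(q/2^g)^n$.
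\end{proof}

\section{From anticodes to channels}\label{sec:channel}

In this section $(\Sigma,P,\theta)$ is an arbitrary cost system. Let $m\geq1$ be an integer with $|\theta|\leq m$, and put $J:=2L(m+1)$. Let $K$ be a power of two with
\begin{equation}\label{eq:K}
K\geq\max(|\Sigma|^2,q^L).
\end{equation}
The input alphabet of our channel is $X:=\Sigma\times[K]^J$. We call the two parts of a letter its \emph{label} and its \emph{payload}, and use the same terms for words. For payloads $s,s'\in[K]^J$, we write $s\equiv_js'$ if their first $j$ symbols agree. For labels $x,x'$ put
\[
\ell(x,x'):=\begin{cases}m&\text{if }x=x',\\m+1-w(x,x')&\text{if }x\neq x'.\end{cases}
\]
Note that $1\leq\ell\leq2m+1\leq J$.

\begin{definition}\label{def:channel}
A set of $L+1$ distinct letters is an \emph{edge} if its elements can be listed as $(x_0,s_0),\dots,(x_L,s_L)$ in such a way that
\begin{equation}\label{eq:edge}
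s_1\equiv_ms_0,\qquad\qquad x_j=x_0\ \text{ and }\ s_j\equiv_{\ell(x_0,x_1)}s_0\quad\text{for }2\leq j\leq L.
\end{equation}
Let $N$ be the channel associated with this hypergraph, as in Definition~\ref{def:hyperchannel}.
\end{definition}
\noindent
Letters satisfying~\eqref{eq:edge} are confusable whether or not they are distinct. We first show that large codes contain large anticodes.

\begin{proposition}\label{prop:converse}
Let $A_n$ be the largest size of a $2n$-anticode in $\Sigma^n$. Then
\[
M_L(N,n)\leq2L\,K^{mn}A_n .
\]
\end{proposition}
\begin{proof}
Let $\mathcal{C}$ be an $L$-code. For $z,z'\in\Sigma^n$, the \emph{$(z,z')$-view} of a codeword consists of the first $\ell(z_k,z'_k)$ payload symbols in position $k$, for all $k$. The \emph{base view} consists of the first $m$ payload symbols in every position.

Call the ordered pair $(z,z')$ \emph{costly} if $\sum_kw(z_k,z'_k)>2n$. Since $\ell\leq m+1-w$, the view of a costly pair has fewer than $(m-1)n$ symbols. Call a codeword with label $z$ \emph{isolated} if, for some costly pair $(z,z')$, at most $L$ codewords have label $z$ and share its $(z,z')$-view. By~\eqref{eq:K}, the number of isolated codewords is at most
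\[
L\,|\Sigma|^{2n}K^{(m-1)n}\leq L\,K^{mn}.
\]

Now fix a value of the base view. Let $Z$ be the set of labels of the non-isolated codewords having this base view. We claim that $Z$ is a $2n$-anticode. If not, there are non-isolated codewords $u^0,u^1$ with this base view whose labels form a costly pair $(z,z')$; in particular $z\neq z'$. As $u^0$ is not isolated, there are further distinct codewords $u^2,\dots,u^L$ with label $z$ and with the same $(z,z')$-view as $u^0$. The $L+1$ distinct codewords $u^0,\dots,u^L$ then satisfy~\eqref{eq:edge} in every position, which is a contradiction.

Similarly, $L+1$ codewords with the same label and the same base view satisfy~\eqref{eq:edge} in every position. Each label therefore occurs at most $L$ times with a given base view. There are $K^{mn}$ base views, so there are at most $LK^{mn}A_n$ non-isolated codewords. Since $A_n\geq1$, the bound follows.
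\end{proof}
\noindent
In the other direction we use random coding with expurgation. The ordering in~\eqref{eq:edge} may be different in each position. This is why we required~\eqref{eq:perfect} for all tuples, and not only for pairs.

\begin{proposition}\label{prop:achieve}
If $\Sigma^n$ has a perfect subset for some $n$, then
\[
C_L(N)\geq\log(qK^m)-\log(2L+2).
\]
\end{proposition}
\begin{proof}
Let $Z\subseteq\Sigma^n$ be perfect. By taking powers we may let $n$ be any multiple of the original length. A \emph{random word} has a uniform label in $Z$ and an independent uniform payload. We will bound the probability $\rho$ that $L+1$ independent random words are confusable.

Condition on their labels $z^0,\dots,z^L$. Put $\theta_k:=\theta(z^0_k,\dots,z^L_k)$, and let $U\subseteq[n]$ be the set of positions in which the labels are not all equal. The letters in position $k$ can be confusable in two ways.
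\begin{itemize}
\item They satisfy~\eqref{eq:edge} in one of the $(L+1)!$ orders. If $k\notin U$, then $\ell(x_0,x_1)=m$ and $\theta_k=0$. If $k\in U$, then $x_1$ must be the only label differing from $x_0$, and $\ell(x_0,x_1)=m+1-\theta_k$. In both cases the probability, for an order compatible with the labels, is
\[
K^{-m-(L-1)\ell(x_0,x_1)}=K^{-Lm-(L-1)(\ind[k\in U]-\theta_k)}.
\]
\item Two of them coincide. This has probability at most $\binom{L+1}2K^{-J}$. Since $|\theta_k|\leq m$, we have $J\geq Lm+(L-1)(\ind[k\in U]-\theta_k)$.
\end{itemize}
The letters in position $k$ are therefore confusable with probability at most
\[
2\,(L+1)!\;K^{-Lm-(L-1)(\ind[k\in U]-\theta_k)}.
\]
Given the labels, different positions are independent, and $\sum_k\theta_k=0$ by~\eqref{eq:perfect}. Hence the words are confusable with conditional probability at most $(2\,(L+1)!)^nK^{-Lmn-|U|}$.

A word of $Z$ is determined by its image under $P$. So at most $q^nq^{L|U|}$ of the $q^{(L+1)n}$ tuples of labels give rise to a particular set $U$. Summing over $U$ and using~\eqref{eq:K},
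\[
\rho\leq(2\,(L+1)!)^n\,(qK^m)^{-Ln}\Big(1+\frac{q^L}K\Big)^n
\leq\frac{(4\,(L+1)!)^n}{(qK^m)^{Ln}}
\leq\Big(\frac{2L+2}{qK^m}\Big)^{Ln}.
\]
The last inequality uses $(L+1)!\leq(L+1)^L$ and $4\leq2^L$.

We may assume that $qK^m>2L+2$, as otherwise there is nothing to prove. Draw $M:=\lfloor(qK^m/(2L+2))^n\rfloor$ independent random words. Then $M^L\rho\leq1$, so the expected number of confusable $(L+1)$-element sets of indices is at most $\binom M{L+1}\rho\leq M/2$. Fix an outcome achieving this bound, and delete one index from each such set. At least $M/2$ indices remain, and no $L+1$ of them carry confusable words. In particular no word occurs more than $L$ times. The distinct remaining words form an $L$-code of size at least $M/(2L)$.

Letting $n\to\infty$ gives the result. Appending a fixed letter to every codeword preserves $L$-codes, so the same bound holds for the lower limit over all lengths.
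\end{proof}

\section{Uncomputability of the capacity}

\begin{theorem}\label{thm:main}
Fix $L\geq2$. There is an algorithm which, given a Turing machine $\TM$ and a positive integer $g$, outputs an $(L+1)$-uniform hypergraph, with associated channel $N$, and an integer $t$, such that:
\begin{enumerate}
\item If $\TM$ halts, then $C_L(N)\geq t+g$.
\item If $\TM$ does not halt, then $C_L(N)\leq t$.
\end{enumerate}
\end{theorem}
\begin{proof}
Apply Theorem~\ref{thm:anticode} with $g':=g+\lceil\log(2L+2)\rceil$ in place of $g$. Output the hypergraph of Definition~\ref{def:channel} for the resulting cost system, together with
\[
t:=\log(qK^m)-g'.
\]
This is an integer, because $q$ and $K$ are powers of two. If $\TM$ halts there is a perfect set, and Proposition~\ref{prop:achieve} gives $C_L(N)\geq t+g'-\log(2L+2)\geq t+g$. If $\TM$ does not halt then $A_n\leq(q/2^{g'})^n$ for all $n$, and Proposition~\ref{prop:converse} gives $C_L(N)\leq t$.
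\end{proof}

\begin{corollary}\label{cor:consequences}
Fix $L\geq2$ and a constant $c>0$. No algorithm can perform any of the following tasks for every channel $N$, or even for every channel associated with an $(L+1)$-uniform hypergraph:
\begin{enumerate}
\item Output a rational number within $c$ of $C_L(N)$.
\item Output a block length $n$ such that $\frac1n\log M_L(N,n)$ is within $c$ of $C_L(N)$.
\item Enumerate rational upper bounds on $C_L(N)$ whose infimum is at most $C_L(N)+c$.
\end{enumerate}
\end{corollary}
\begin{proof}
Given $\TM$, apply Theorem~\ref{thm:main} with $g>2c$. Comparing the number in the first task with $t+g/2$ would decide whether $\TM$ halts. The second task would solve the first with $c+1$ in place of $c$, because $M_L(N,n)$ can be found by exhaustive search. In the third task, an upper bound less than $t+g$ appears precisely when $\TM$ does not halt. Running the enumeration in parallel with $\TM$ would again decide the halting problem.
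\end{proof}

\begin{remark}[Quantum and covariant channels]
A classical channel is a channel between commutative $C^*$-algebras. If these are given the trivial action of a compact quantum group, it is a covariant channel in the sense of~\cite{Verdon}. Corollary~\ref{cor:consequences} therefore also applies to list decoding over quantum and covariant channels. The confusability graphs of our channels are complete, so the difficulty lies in the part of the underlying relation which the graph forgets.
\end{remark}

\begin{remark}[List size one]
In Proposition~\ref{prop:converse}, the costly pair of labels is carried by the codewords $u^0,u^1$, while the collision of payloads occurs between $u^0$ and $u^2$. The pigeonhole principle applies because $u^0$ and $u^2$ have the same label. With only two codewords available, one would need a collision between payloads attached to different labels, and a code can prevent this by making the payload depend on the label. We do not know how to avoid this problem for $L=1$.
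\end{remark}

\end{document}
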